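# Signed Averaging and the Weak Pigeonhole Principle in the Polynomial Calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the size of refutations of the weak pigeonhole principle in polynomial calculus resolution (PCR). Proving superpolynomial lower bounds for $n$ holes and $n^2$ or more pigeons is a long-standing open problem. We show that, over every field, a refutation with $m$ pigeons contains $2^{\Omega(n/\log^5 m)}$ distinct monomials, and $2^{\Omega(n^{1/6})}$ regardless of $m$. For polynomially many pigeons, the exponent is optimal up to polylogarithmic factors. The proof uses averaging as a lower bound method: with suitable signed weights, averaging cancels all monomials of a refutation that are far from one centre.

## 1 Introduction

A basic test for lower bound methods in proof complexity is the *weak pigeonhole principle*, which says that $m$ pigeons do not fit into $n$ holes when $m$ is much larger than $n$. Additional pigeons can only make refutations shorter, and the classical methods stop working at $m=n^2$. For resolution, Haken's bound for $m=n+1$ [10] was extended beyond this threshold only much later, by Raz [13] and Razborov [16].

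*Polynomial calculus resolution* (PCR) [1, 5] extends resolution by linear algebra over a field. Razborov [14] proved a linear *degree* lower bound for any number of pigeons. However, the passage from degree to *size* [11] loses a factor that depends on the number of variables. Even on sparse versions of the principle [2, 12], it gives nothing once $m\ge n^2$. Size lower bounds in this range have remained an open problem [7, 15, 17], and we are not aware of any superpolynomial one. Garlík, Gryaznov, Ren and Tzameret [8] recently obtained such bounds over $\mathbb F_2$ for the weak rank principle, a stronger statement whose hardness does not imply that of the pigeonhole principle.

In this paper we solve the problem for the standard clausal encoding $\mathrm{PHP}^m_n$.

**Theorem 1.** *There is a constant $c>0$ such that, for all $m>n\ge1$ and over every field, each PCR refutation of $\mathrm{PHP}^m_n$ contains at least $2^{cn/\log^5 m}$ distinct monomials.*

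**Corollary 2.** *For all $m>n$ and over every field, each PCR refutation of $\mathrm{PHP}^m_n$ contains $2^{\Omega(n^{1/6})}$ distinct monomials.*

Averaging also appears in the work of Dawar, Grädel, Kullmann and Pago [6] on symmetric proofs in the Ideal Proof System. They symmetrise a certificate by averaging its images under a group. This operation is linear, so it can be analysed monomial by monomial, however the certificate was computed. They also observe an obstacle: in positive characteristic, the contributions of a whole orbit may cancel.

Our proof relies on a similar cancellation. We average over the group that permutes the pigeons independently at each hole, with signed weights that produce cancellation in every characteristic. The weights keep the current line of the refutation non-zero, but annihilate every monomial that is far from a certain centre. The line then behaves like a single clause. As we walk backwards through the refutation, we renew a small random part of the weights at each step, so that the centre moves slowly.

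To control the centre, we use Razborov's pigeon filter and dimension argument for resolution [16], which we reprove in the appendix. Our weights come from the isolation technique behind probabilistic polynomials for disjunction [3, 19]. Killing products by making one factor vanish is familiar from depth-three circuit lower bounds [9].

The table compares the size bounds. The upper bounds are due to Buss and Pitassi [4] and hold already for resolution.

| | $m\le n^{2-\varepsilon}$ | $m=n^{O(1)}$ | $m$ unbounded |
|---|---|---|---|
| Resolution [16] | $2^{\Omega(n/\log^2 n)}$ | $2^{\Omega(n/\log^2 n)}$ | $2^{\Omega(n^{1/3})}$ |
| PCR, via degree | $2^{n^{\Omega(1)}}$ | none | none |
| PCR, this paper | $2^{\Omega(n/\log^5 n)}$ | $2^{\Omega(n/\log^5 n)}$ | $2^{\Omega(n^{1/6})}$ |
| Upper bound | $2^{O(n)}$ | $2^{O(n)}$ | $2^{O(\sqrt{n\log n})}$ |

## 2 Preliminaries

Throughout, $\mathbb F$ is a field, logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. Pigeons are elements $i\in[m]$ and holes are elements $h\in[n]$. We set
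$$T:=\lceil\log m\rceil+2,\qquad A:=64T.$$

### 2.1 Rectangles and product functionals

Let $H\subseteq[n]$. Vectors $u_h\in\mathbb F^{[m]}$, for $h\in H$, define the *product function* $u=\bigotimes_h u_h$ on $[m]^H$, with $u(g)=\prod_h u_h(g(h))$. We always regard a product function as given together with its factors. Hole $h$ is *allowed* for pigeon $i$ by $u$ if $u_h(i)\neq0$, and we write
$$d_i(u):=|\{h : u_h(i)=0\}|.$$
A *rectangle* is a product function on $[m]^{[n]}$ whose factors are non-zero $0/1$-vectors.

Linear functionals $\ell_h$ on $\mathbb F^{[m]}$ define the *product functional* $L=\bigotimes_h\ell_h$, determined by $L(u)=\prod_h\ell_h(u_h)$ and linearity. Applying the $\ell_h$ only at some holes leaves a function of the remaining holes, which we call a *contraction*. Evaluation at pigeon $i$ is the functional $\delta_i$.

A *placement* is an injective partial map $a$ from pigeons to holes. For a function $q$ on $[m]^H$, we obtain $q|_a$ by fixing the argument $a(i)$ to $i$ whenever $a(i)\in H$.

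### 2.2 Tail bounds

We use the following Chernoff bounds. If $Y$ is a sum of independent $0/1$-variables with mean $\mu\le\nu$, and $0<t\le\nu$, then
$$\Pr[\,|Y-\mu|\ge t\,]\le 2e^{-t^2/(3\nu)},\qquad \Pr[Y\le\mu/2]\le e^{-\mu/8}.\tag{1}$$

## 3 Algebraic Proof Systems

### 3.1 Polynomial calculus resolution

In PCR, each variable $x$ has a twin $\bar x$, and both are called *literals*. The *logical axioms* are $x^2-x$ and $x+\bar x-1$. A *refutation* of a set of polynomials is a sequence of polynomials, called *lines*, that ends in $1$. Each line is one of the following:

- a given polynomial or a logical axiom;
- a linear combination of two earlier lines;
- the product of an earlier line with a literal.

We count only the *distinct* monomials occurring in a refutation. A lower bound for this measure implies one for the usual size.

### 3.2 The pigeonhole principle

**Definition 3.** The system $\mathrm{PHP}^m_n$ has variables $x_{ih}$ for $i\in[m]$ and $h\in[n]$. It consists of

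- the *pigeon axioms* $P_i:=\prod_{h}\bar x_{ih}$, for $i\in[m]$;
- the *hole axioms* $x_{ih}x_{i'h}$, for $h\in[n]$ and $i\ne i'$;
- the *onto axioms* $\prod_i\bar x_{ih}$, for $h\in[n]$.

The onto axioms are often omitted. Including them makes our lower bound stronger.

We read polynomials as functions of $g\in[m]^{[n]}$, where $g(h)$ is the pigeon in hole $h$. Thus $x_{ih}$ is the indicator of $g(h)=i$, and $\bar x_{ih}$ is the indicator of $g(h)\neq i$. All axioms other than the pigeon axioms become the zero function. Each literal depends on one hole only, and each monomial becomes zero or a rectangle. In particular, $P_i$ is a rectangle with $d_i(P_i)=n$.

## 4 Signed Averaging

The group $\mathrm{Sym}_m^n$ acts transitively on $[m]^{[n]}$ and maps rectangles to rectangles. Hence a product functional can be read as a weighted average of the images of a function under this group, evaluated at a fixed point. We first choose the weights at one hole.

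### 4.1 Cancellation at a single hole

**Lemma 4.** *For every non-zero $f\in\mathbb F^{[m]}$ there is a random linear functional $\ell$ with the following properties. We always have $\ell(f)\ne0$. For every $0/1$-vector $v$ that is not a scalar multiple of $f$, we have $\Pr[\ell(v)=0]\ge 1/(32T)$.*

*Proof.* After scaling, we may assume $f(\omega)=1$ for some $\omega\in[m]$. With probability $1/2$, let $\ell=\delta_\omega$. Otherwise, choose $s\in[T-1]$ uniformly, and form a set $Y$ by including each pigeon other than $\omega$ independently with probability $2^{-s}$. For each $y\in Y$, choose $b_y$ uniformly from $\{0,1\}\setminus\{f(y)\}$, and put
$$\ell(u):=u(\omega)-\sum_{y\in Y}\frac{u(y)-f(y)\,u(\omega)}{b_y-f(y)}.$$
In both cases $\ell(f)=1$.

If $v(\omega)=0$, the first case annihilates $v$. So let $v(\omega)=1$. The set $N=\{y: v(y)\ne f(y)\}$ is then non-empty. If $Y\cap N=\{y\}$ and $b_y=v(y)$, we get $\ell(v)=1-1=0$.

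There is an $s\in[T-1]$ with $2^{s-2}<|N|\le2^{s-1}$. For this $s$,
$$\Pr[\,|Y\cap N|=1\,]\ge |N|2^{-s}(1-|N|2^{-s})\ge 1/8.$$
The choice $b_y=v(y)$ is made with probability at least $1/2$. Altogether, the probability is at least $\frac12\cdot\frac1{T-1}\cdot\frac18\cdot\frac12$. ∎

The next example shows that our lower bound has to use the fact that the factors are $0/1$-vectors. It is an instance of Ben-Or's interpolation trick (see [18]).

**Example 5.** Let $\alpha_1,\dots,\alpha_{n+1}\in\mathbb F$ be distinct and non-zero, and let $\alpha_i=0$ for $i>n+1$. The expression $G(t)=\prod_h(1-t\alpha_{g(h)})$ has degree at most $n$ in $t$, and $G(0)=1$. By interpolation, $1$ is a linear combination of the product functions $G(1/\alpha_i)$ for $i\le n+1$. Each $G(1/\alpha_i)$ vanishes whenever pigeon $i$ has a hole, so it is a multiple of $P_i$. Thus $n+1$ general product functions suffice for a refutation.

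### 4.2 Concentration around a centre

Let $L=\bigotimes\ell_h$ be a product functional and $f=\bigotimes f_h$ a product function with non-zero factors, called the *centre*. For a rectangle $M$, define
$$D(M):=\{h: M_h\text{ is not a scalar multiple of }f_h\},\qquad Z(M):=\{h:\ell_h(M_h)=0\}.$$
The *excess* of $M$ on a set $H$ of holes is
$$\operatorname{exc}_H(M):=|D(M)\cap H|-A\,|Z(M)\cap H|.$$
It depends only on the $\ell_h$ and $f_h$ with $h\in H$, and it is additive in $H$. We omit the subscript when $H=[n]$. If the excess is small, then a rectangle far from the centre has many vanishing factors.

**Lemma 6.** *Let $\mathcal M$ be a set of fewer than $2^r$ rectangles, and let $q$ be a non-zero function on $[m]^H$. There are functionals $\ell_h$ and non-zero vectors $f_h$, for $h\in H$, such that*
$$\Big(\bigotimes_{h\in H}\ell_h\Big)(q)\neq0\qquad\text{and}\qquad \operatorname{exc}_H(M)\le Ar\ \text{ for all }M\in\mathcal M.$$
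*If $q$ is constant, then every $f_h$ is constant.*

*Proof.* We contract the holes one at a time, keeping the function non-zero. When we reach $h$, we fix the other remaining arguments so that the resulting function $f_h$ of $g(h)$ is non-zero. We then draw $\ell_h$ from Lemma 4 for $f_h$ and contract at $h$. The result is non-zero because $\ell_h(f_h)\ne0$. A constant function stays constant during this process.

Fix $M\in\mathcal M$, and condition on everything that happens before $\ell_h$ is drawn. If $h\notin D(M)$, then $\operatorname{exc}_{\{h\}}(M)=0$. If $h\in D(M)$, Lemma 4 gives
$$\mathbb E\big[e^{\operatorname{exc}_{\{h\}}(M)/A}\big]\le e^{1/A}\Big(1-\frac{1-e^{-1}}{32T}\Big)\le e^{1/A-1/(64T)}=1.$$
Hence $\mathbb E[e^{\operatorname{exc}_H(M)/A}]\le1$. By Markov's inequality, $\operatorname{exc}_H(M)>Ar$ has probability at most $e^{-r}$. A union bound over $\mathcal M$ finishes the proof. ∎

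The last lemma of this section lets us place a pigeon without making a function vanish, provided that all of its terms are close to the centre.

**Lemma 7.** *Let $q$ be a non-zero function on $[m]^H$, let $i$ be a pigeon, and let $Y\subseteq H$ satisfy $f_h(i)\ne0$ for all $h\in Y$. Suppose that $q$ is a linear combination of product functions $u$, each of which has some $h\in Y$ with $u_h$ a scalar multiple of $f_h$. Then $q|_{i\mapsto h}\ne0$ for some $h\in Y$.*

*Proof.* Choose $g$ with $q(g)\ne0$. Let $L'$ be the product functional whose factor at $h$ is $\delta_{g(h)}$ for $h\notin Y$, and
$$\delta_{g(h)}-\frac{f_h(g(h))}{f_h(i)}\,\delta_i\qquad\text{for }h\in Y.$$
For $h\in Y$ this factor annihilates $f_h$. So $L'$ annihilates every term of $q$, and $L'(q)=0$.

Now expand $L'$. One summand is evaluation at $g$, and every other summand has a factor $\delta_i$ at some $h\in Y$. If all the functions $q|_{i\mapsto h}$ with $h\in Y$ were zero, we would get $L'(q)=q(g)\ne0$. ∎

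## 5 Lower bounds

Fix a PCR refutation of $\mathrm{PHP}^m_n$ with $S$ distinct monomials, and let $\mathcal M$ be the set of rectangles they define. Every line lies in the span of $\mathcal M$. Put $r:=\lfloor\log S\rfloor+1$, so that $|\mathcal M|<2^r$. We derive a contradiction from the assumption
$$r\le\varepsilon n/T^5,\tag{2}$$
where $\varepsilon>0$ is a sufficiently small absolute constant. Our parameters are
$$\Delta:=\frac nT,\qquad K:=\frac{\Delta}{10},\qquad \sigma:=\frac1{10T},\qquad E:=\frac{\sigma K}{4A},\qquad w:=48rT.$$
Note that $\sigma n=K$. For small $\varepsilon$, assumption (2) forces $n$ to be large, so $T\ge4$. It also implies
$$E\ge1,\qquad A(r+1)+w\le\sigma K/2,\tag{3}$$
$$2(2S+1)\,e^{-E^2/(3K)}+2w(n+1)^w\,e^{-\sigma^2K/3}<1.\tag{4}$$
For (3), we have $E=\Theta(n/T^3)$ and $\sigma K=\Theta(n/T^2)$, while $A(r+1)+w\le176rT$. For the first term of (4), we have $E^2/K=\Theta(n/T^5)$ and $\log(2S+1)=O(r)$. For the second, $\sigma^2K=\Theta(n/T^3)$, and $\log(w(n+1)^w)=O(rT^2)$ because $n+1\le m\le2^T$.

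### 5.1 Heavy pigeons

Given thresholds $\theta_1,\dots,\theta_m$, call pigeon $i$ *heavy* for a rectangle $M$ if $d_i(M)>\theta_i-\Delta$, and *very heavy* if $d_i(M)\ge\theta_i+2\Delta$. The next lemma contains what we need from Razborov's argument [16]. It is proved in Appendix A.

**Lemma 8.** *There are thresholds $\theta_i\in[\Delta,n-2\Delta]$ and a family of partial maps from pigeons to holes, called* good, *with the following properties.*

1. *The empty map is good, and restrictions of good maps are good.*
2. *If $a$ is good and $i\notin\operatorname{dom}a$, then $a\cup\{i\mapsto h\}$ is good for all but fewer than $n-\theta_i-\Delta$ holes $h$.*
3. *Let $M\in\mathcal M$. If some good map sends every very heavy pigeon of $M$ to a hole allowed for it by $M$, then at most $w$ pigeons are heavy for $M$.*

We fix such thresholds and such a family.

### 5.2 Walking through the refutation

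**Definition 9.** A *position* for a line $p$ consists of a product functional $L=\bigotimes\ell_h$, a centre $f$ and a placement $a$, such that

- **(I1)** $L(p)\ne0$;
- **(I2)** $\operatorname{exc}(M)\le K$ for all $M\in\mathcal M$;
- **(I3)** $a$ is good, and $\ell_{a(i)}=\delta_i$ for all $i\in\operatorname{dom}a$;
- **(I4)** $d_i(f)\le\theta_i+2K$ for all $i\notin\operatorname{dom}a$.

**Lemma 10.** *Let $(L,f,a)$ be a position for $p$. Then $p$ is not an axiom, and the set $I:=\{i:d_i(f)>\theta_i\}$ has at most $w$ elements.*

*Proof.* Consider any $M\in\mathcal M$ with $L(M)\ne0$. One exists by (I1). We have $Z(M)=\emptyset$, so $|D(M)|\le K$ by (I2). Consequently $|d_i(M)-d_i(f)|\le K$ for every pigeon $i$.

If $i$ is very heavy for $M$, then $d_i(f)\ge\theta_i+2\Delta-K>\theta_i+2K$. By (I4), $i\in\operatorname{dom}a$. Since $\ell_{a(i)}=\delta_i$ does not annihilate $M_{a(i)}$, the hole $a(i)$ is allowed for $i$ by $M$. By Lemma 8(3), at most $w$ pigeons are heavy for $M$. Every pigeon in $I$ is heavy for $M$, so $|I|\le w$.

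By (I1), $p$ is not the zero function, so the only axioms it could be are the $P_i$. In that case we could take $M=P_i$ above. But $i$ is very heavy for $P_i$ and has no allowed hole. ∎

The main step is to pass from a product to its premise.

**Lemma 11.** *Let $p$ be a line and $y$ a literal. If the line $yp$ has a position, then so does $p$.*

*Proof.* Let $(L,f,a)$ be a position for $yp$, and let $h_0$ be the hole on which $y$ depends. Let $I$ be as in Lemma 10. Until Step 4, the sets $D(M)$ and $Z(M)$ refer to $L$ and $f$.

**Step 1: Choosing the holes to renew.** For a good placement $b$ with $\operatorname{dom}b\subseteq I$, and a pigeon $i\in I$ outside both $\operatorname{dom}a$ and $\operatorname{dom}b$, put
$$X(b,i):=\{h: f_h(i)\ne0\text{ and }b\cup\{i\mapsto h\}\text{ is good}\}.$$
By (I4) and Lemma 8(2),
$$|X(b,i)|>(n-\theta_i-2K)-(n-\theta_i-\Delta)=8K.$$
There are at most $w(n+1)^w$ such pairs $(b,i)$.

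Form $U\subseteq[n]$ by including each hole independently with probability $\sigma$. By (1) with $\nu=K$, and by (4), some outcome satisfies both of the following:
$$\big|\,|X\cap U|-\sigma|X|\,\big|\le E\quad\text{for }X=[n]\text{ and all }X=D(M),\ X=Z(M)\text{ with }M\in\mathcal M,\tag{5}$$
$$|X(b,i)\cap U|>7\sigma K\quad\text{for all pairs }(b,i).\tag{6}$$
Fix such a $U$ and set $V:=U\cup\{h_0\}$. Then $|V|\le K+E+1\le2K$.

**Step 2: The terms that survive outside $V$.** Let $q$ be the function on $[m]^V$ obtained by contracting $p$ with $\ell_h$ at all $h\notin V$. The same contraction of $yp$ is $yq$, because $h_0\in V$. By (I1) and (I3), $(yq)|_a\ne0$. Hence $q|_a\ne0$.

The function $q$ is a linear combination of the products $\bigotimes_{h\in V}M_h$ for those $M\in\mathcal M$ with $Z(M)\subseteq V$. For such an $M$, (5) gives $|Z(M)|\le\sigma|Z(M)|+E+1$, so $|Z(M)|\le4E$. Then (I2) gives $|D(M)|\le K+4AE\le2K$. Applying (5) once more,
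$$|D(M)\cap U|\le2\sigma K+E\le3\sigma K.\tag{7}$$

**Step 3: Placing the pigeons of $I$.** Let $b$ be the restriction of $a$ to $I$. It is good, and $q|_b\neq0$. We extend $b$ to all of $I$, one pigeon at a time and using only holes of $U$, while keeping these two properties.

Let $i\in I\setminus\operatorname{dom}b$. Then $i\notin\operatorname{dom}a$. Let $Y$ consist of the holes in $X(b,i)\cap U$ that $b$ does not use. By (6) and (3),
$$|Y|>7\sigma K-w>6\sigma K.$$
By (7), each $M$ that contributes to $q$ has a hole of $Y$ outside $D(M)$. So Lemma 7 applies to $q|_b$ and yields $h\in Y$ with $q|_{b\cup\{i\mapsto h\}}\ne0$. The map $b\cup\{i\mapsto h\}$ is a good placement by the definition of $Y$.

In the end we have a good placement $a'$ with domain $I$ and $q|_{a'}\neq 0$. Every pair $i\mapsto h$ of $a'$ with $h\notin V$ belongs to $a$.

**Step 4: The new position.** We define $L'=\bigotimes\ell'_h$ and $f'$ hole by hole.

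- For $h\notin V$, keep $\ell_h$ and $f_h$.
- For $h=a'(i)\in V$, let $\ell'_h=\delta_i$, and let $f'_h$ be the indicator vector of $i$.
- On the remaining holes of $V$, take the functionals and vectors that Lemma 6 provides for $q|_{a'}$.

Then $L'(p)\ne0$, which is (I1), and (I3) holds by construction. The centre has changed only on $V$. So every $i\notin I$ satisfies $d_i(f')\le d_i(f)+|V|\le\theta_i+2K$, which is (I4).

It remains to check (I2). Let $M\in\mathcal M$. By (5), the old position satisfies
$$\operatorname{exc}_{[n]\setminus U}(M)\le(1-\sigma)\operatorname{exc}(M)+(A+1)E\le(1-\sigma)K+\sigma K/2.$$
Removing $h_0$ from this set of holes raises the excess by at most $A$, and outside $V$ nothing has changed. The holes of $V$ used by $a'$ contribute at most $w$ to the new excess. The other holes of $V$ contribute at most $Ar$, by Lemma 6. By (3), the new excess is therefore at most
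$$(1-\sigma)K+\sigma K/2+A+w+Ar\le K.\qquad ∎$$

### 5.3 Proofs of the main results

*Proof of Theorem 1.* Assume (2). Apply Lemma 6 with $H=[n]$ and $q=1$. The resulting centre has $d_i(f)=0$ for all $i$, and all excesses are at most $Ar\le K$. Together with the empty placement, this is a position for the last line of the refutation.

Now consider the earliest line that has a position. By Lemma 10, it is not an axiom. By Lemma 11, it is not the product of an earlier line with a literal. Nor is it a linear combination of two earlier lines: $L$ would be non-zero on one of them, and the same triple would be a position for that line. This is a contradiction.

Hence $r>\varepsilon n/T^5$. A refutation contains the monomial $1$ and at least one pigeon axiom, so $S\ge2$ and $r\le2\log S$. Since $T\le4\log m$, the theorem follows. ∎

*Proof of Corollary 2.* Suppose that a refutation with $S$ distinct monomials uses $m'$ pigeon axioms. Then $m'\le S$. Moreover $m'>n$, since otherwise a suitable map from the holes to the pigeons would satisfy all the axioms used.

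For every other pigeon $i$, substitute $x_{ih}=0$ and $\bar x_{ih}=1$. This yields a refutation of $\mathrm{PHP}^{m'}_n$ with at most $S$ distinct monomials. By Theorem 1, $\log S\ge cn/\log^5m'\ge cn/\log^5S$. Thus $\log S\ge(cn)^{1/6}$. ∎

## 6 Conclusion and future work

We have shown that the weak pigeonhole principle is exponentially hard for PCR, for any number of pigeons and over any field. Two questions stand out.

The first concerns the *functional* principle, which also has the axioms $x_{ih}x_{ih'}$ for $h\ne h'$, and the related encoding with linear axioms $\sum_hx_{ih}-1$ used in [6]. Our proof covers neither, because it relies on all axioms of small degree vanishing on $[m]^{[n]}$. An extension would presumably have to combine signed averaging with the degree lower bound of [14].

The second is the exact exponent for unboundedly many pigeons, which we have placed between $1/6$ and $1/2$. Even for resolution it is only known to lie between $1/3$ and $1/2$.

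## A Thresholds and good maps

We prove Lemma 8, following the argument of Razborov [16] with our parameters. Put $w_0:=rT$, so that $w=48w_0$.

**Choosing the thresholds.** Choose $t_1,\dots,t_m\in[T-2]$ independently, with distribution function
$$F(t):=\Pr[t_i\le t]=\min\{1,2^{t-(T-2)}\}\qquad(t\ge1).$$
Let $\theta_i:=t_i\Delta$. Then $\theta_i\in[\Delta,n-2\Delta]$.

Fix $M\in\mathcal M$ and a pigeon $i$, and let $j=\lfloor d_i(M)/\Delta\rfloor$. The pigeon is very heavy exactly if $t_i\le j-2$, and it is heavy only if $t_i\le j+1$. For $j\ge3$ we have $F(j+1)\le8F(j-2)$. For $j\le2$ we have $F(j+1)\le F(3)\le8/m$. So if $\mu$ is the expected number of very heavy pigeons for $M$, then the expected number of heavy ones is at most $8\mu+8$.

We apply (1) in two cases.

- If $\mu\ge2w_0$, then fewer than $w_0$ pigeons are very heavy with probability at most $e^{-w_0/4}\le e^{-r}$.
- If $\mu<2w_0$, then the expected number of heavy pigeons is at most $24w_0$. More than $w$ are heavy with probability at most $2e^{-8w_0}\le e^{-r}$.

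Since $|\mathcal M|<2^r$, we can fix thresholds for which every $M\in\mathcal M$ has at least $w_0$ very heavy pigeons or at most $w$ heavy ones. Call $M$ *wide* in the first case, and fix a set $W_M$ of exactly $w_0$ very heavy pigeons for it.

**Choosing the good maps.** Let $k_i:=\lceil n-\theta_i-\Delta\rceil$, so that $1\le k_i\le n$. Consider the polynomials $\lambda\in\mathbb Q[z_1,\dots,z_m]$ of degree less than $k_i$ in each $z_i$. They form a space of dimension $\prod_ik_i$.

For each wide $M$, we require that $\lambda$ becomes the zero polynomial whenever every $z_i$ with $i\in W_M$ is replaced by a hole allowed for $i$ by $M$. Here holes are read as integers. Each such pigeon has at most $n-\theta_i-2\Delta\le k_i-\Delta$ allowed holes. The number of homogeneous linear conditions for $M$ is therefore at most
$$\prod_{i\in W_M}(k_i-\Delta)\prod_{i\notin W_M}k_i\ \le\ \Big(1-\frac\Delta n\Big)^{w_0}\prod_ik_i\ \le\ e^{-r}\prod_ik_i.$$
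There are fewer than $2^r$ wide rectangles, so some $\lambda\ne0$ meets all the conditions.

Call a partial map $a$ *good* if substituting $z_i=a(i)$ for all $i\in\operatorname{dom}a$ leaves a non-zero polynomial. Property 1 is immediate. Property 2 holds because a non-zero polynomial of degree less than $k_i$ in $z_i$ is annihilated by at most $k_i-1<n-\theta_i-\Delta$ values of $z_i$.

For Property 3, suppose that a good map sends all very heavy pigeons of $M$ to allowed holes. Then $M$ is not wide, since otherwise the restriction of this map to $W_M$ would annihilate $\lambda$. So at most $w$ pigeons are heavy for $M$. ∎
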